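\documentclass[reqno,12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{cor}[prop]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\tr}{tr}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\rr}{\mathbb R}
\newcommand{\hh}{\mathbb H}
\newcommand{\mc}{\mathcal}
\newcommand{\til}{\widetilde}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\lambda}
\newcommand{\one}{\mathbf 1}
\newcommand{\bt}{\mathbf t}
\newcommand{\br}{\mathbf r}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\BR}{m^{\mathrm{BR}}}

\title[A fractal Weyl law for shot noise]{A fractal Weyl law for shot noise\\ on hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Divide the funnels of a convex co-compact hyperbolic surface into two
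groups, and consider the block of the scattering matrix which describes
transmission from one group to the other. We prove that its singular
values away from $0$ and $1$ obey a fractal Weyl law at high frequency $k$,
with exponent the dimension $\delta$ of the limit set. In particular, the
shot noise is asymptotic to an explicit positive multiple of $k^\delta$.
This establishes for these surfaces the Ehrenfest time law for the Fano
factor predicted by Agam, Aleiner and Larkin. The results hold for all
$\delta\in(0,1)$, with no genericity assumption and no averaging in
frequency.
\end{abstract}

\maketitle

\addtocounter{section}{1}

We study the high frequency distribution of the \emph{transmission
eigenvalues} of an open chaotic system. If the ends of the system are
divided into a source and a drain, these are the eigenvalues
$T_j\in[0,1]$ of $\bt^*\bt$, where $\bt$ is the block of the scattering
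matrix going from the source to the drain. Their sum is the
\emph{conductance}, and $\sum T_j(1-T_j)$ is the \emph{shot noise}. A
classical trajectory is either transmitted or reflected, so the noise is
a wave effect. Agam--Aleiner--Larkin~\cite{AAL} predicted that the ratio
of noise to conductance, called the \emph{Fano factor}, is proportional to
$e^{-\tau_E/\tau_D}$, where $\tau_E$ is the Ehrenfest time and $1/\tau_D$
is the classical escape rate.

Nonnenmacher--Zworski~\cite{NZ} interpreted this prediction as a fractal
Weyl law and proved it for a Walsh quantized baker's map, in which the
Fourier transform is replaced by an exactly solvable substitute. To our
knowledge it has remained open for every Laplacian or Schr\"odinger
operator with a fractal trapped set. We prove it for all convex co-compact
hyperbolic surfaces with at least two funnels~-- see
Theorem~\ref{t:noise}.

We also obtain the limiting distribution of the $T_j$ inside $(0,1)$~--
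see Theorem~\ref{t:distribution}. Both results come from a comparison
between the surface and its universal cover, Theorem~\ref{t:cover}, which
requires following waves slightly beyond the Ehrenfest time.

\subsection{Conductance and shot noise}

Let $M=\Gamma\backslash\hh^2$ be a convex co-compact hyperbolic surface of
infinite area, with $\Gamma\subset G:=\mathrm{PSL}_2(\rr)$ torsion free and
non-elementary. Let $\Lambda\subset\partial\hh^2$ be the limit set,
$\delta\in(0,1)$ its Hausdorff dimension, and
$\Omega=\partial\hh^2\setminus\Lambda$. The boundary at infinity
$Y=\Gamma\backslash\Omega$ has one circle for each funnel. We fix a
decomposition $Y=Y_1\sqcup Y_2$ into nonempty unions of circles, and denote
by $\Omega_1,\Omega_2\subset\Omega$ the preimages.

Let $S(k)$ be the scattering matrix of the Laplacian at the energy
$\frac14+k^2$. It is a unitary operator on $L^2(Y)$, recalled
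in~\S\ref{s:setup}. Put
\[
\bt=\one_{Y_2}S(k)\one_{Y_1},\qquad
\br=\one_{Y_1}S(k)\one_{Y_1},\qquad T=\bt^*\bt .
\]
The operator $T$ is smoothing. We write $T_j(k)$ for its nonzero
eigenvalues, and
\[
\mc G(k)=\sum_jT_j(k),\qquad \mc N(k)=\sum_jT_j(k)\big(1-T_j(k)\big).
\]

The constants in the asymptotics are easiest to write in the half-plane
model, with $\infty\in\Omega_2$. Let $\mu$ be a Patterson--Sullivan measure
on $\Lambda\subset\rr$, so that $\mu(\gamma E)=\int_E|\gamma'|^\delta d\mu$
for $\gamma\in\Gamma$. Let $|m|$ be the total mass of the
Bowen--Margulis--Sullivan measure $|x-y|^{-2\delta}d\mu(x)d\mu(y)d\tau$ on
the unit tangent bundle of $M$. Define the positive numbers
\begin{equation}
  \label{e:VI}
\mc V=\int\limits_{\Gamma\backslash(\Omega_1\times\Omega_2)}
\frac{dy\,dy'}{|y-y'|^2},\qquad
\mc I=\int\limits_{\Gamma\backslash(\Omega_1\times\Omega_2\times\Lambda)}
\frac{dy\,dy'\,d\mu(x)}{|y-y'|^{2-\delta}|y-x|^\delta|y'-x|^\delta}.
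\end{equation}
Both are finite, since $y$ can be restricted to a compact subset of
$\Omega_1$ and $\delta<1$. Up to normalization, $\mc V$ is the Liouville
measure of the set of geodesics which go from $Y_1$ to $Y_2$.

\begin{theo}
  \label{t:noise}
As $k\to+\infty$,
\begin{equation}
  \label{e:main}
\mc G(k)=\frac{\mc V}{\pi}\,k+\mc O\big(k^{\frac{1+\delta}2}\big),\qquad
\mc N(k)=C_M\,k^\delta+o(k^\delta),
\end{equation}
where, with $\mathbf\Gamma$ the Euler function,
\begin{equation}
  \label{e:CM}
C_M=\frac{2^\delta\,\mathbf\Gamma(2-\delta)\cos(\pi\delta/2)}{4\pi^2}
\cdot\frac{\mc I^2}{|m|}>0 .
\end{equation}
\end{theo}

On $M$ the Lyapunov exponent is $1$ and the escape rate is $1-\delta$.
With $\tau_E=\log k$ and $\tau_D=(1-\delta)^{-1}$, we thus get the
predicted law
\[
\frac{\mc N(k)}{\mc G(k)}\sim\frac{\pi C_M}{\mc V}\,e^{-\tau_E/\tau_D}.
\]
The value $1/4$ of the prefactor in~\cite{AAL} refers to two small equal
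openings. Here the openings are fixed and the prefactor depends on the
geometry. We do not treat billiards or variable curvature.

Formula~\eqref{e:CM} can be tested on the hyperbolic cylinder with neck
length $\ell$, which is excluded from the theorem. There
$T_j=\sinh^2\pi k/(\sinh^2\pi k+\cosh^2(2\pi^2j/\ell))$, $j\in\mathbb Z$, so
$\mc N(k)$ is asymptotically periodic with mean $\ell/2\pi^2$. This is the
value of~\eqref{e:CM} for $\delta=0$ and $\mc I=|m|=2\ell$.

\subsection{Distribution of transmission eigenvalues}

The noise is the total mass of a limiting distribution.

\begin{theo}
  \label{t:distribution}
There is a positive measure $\nu$ on $(0,1)$, given by~\eqref{e:nu} and
satisfying $\int\la(1-\la)\,d\nu=C_M$, such that for all
$F(\la)=\la(1-\la)p(\la)$ with $p\in C([0,1])$,
\begin{equation}
  \label{e:distribution}
\lim_{k\to+\infty}k^{-\delta}\sum_jF\big(T_j(k)\big)=\int F\,d\nu .
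\end{equation}
\end{theo}

Approximating indicator functions from above and below, and using
$|\one_{[a,1]}(\la)-\la|\leq C_a\la(1-\la)$, we deduce

\begin{cor}
If $0<a<b<1$ are not atoms of $\nu$, then
\[
\begin{gathered}
\#\{j:\ T_j(k)\geq a\}=\frac{\mc V}{\pi}\,k
+\mc O\big(k^{\frac{1+\delta}2}\big),\\
\#\{j:\ a\leq T_j(k)\leq b\}=\nu([a,b])\,k^\delta+o(k^\delta).
\end{gathered}
\]
Moreover, $\nu([a,b])>0$ when $a$ and $1-b$ are small enough.
\end{cor}

\subsection{Relation with the universal cover}

The scattering matrix of $\hh^2$ can be written as a unitary operator
$\til S(k)$ on $L^2(\Omega)$ which commutes with $\Gamma$. We define
$\til\bt,\til\br,\til T$ from it using $\Omega_1,\Omega_2$ in place of
$Y_1,Y_2$, and let $\tr_\Gamma$ be the von Neumann trace, see
\S\ref{s:setup}.

\begin{theo}
  \label{t:cover}
For each polynomial $F$ with $F(0)=F(1)=0$ there is $c>0$ such that
\[
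\tr F(T)=\tr_\Gamma F(\til T)+\mc O(k^{\delta-c})\quad\text{as }k\to+\infty.
\]
\end{theo}

The right hand side is evaluated in Section~\ref{s:cover}. It comes from
the $1/k$-neighbourhood of $\Lambda$, where $\til S(k)$ becomes the Fourier
transform after rescaling. The rescaled pictures are distributed according
to the Burger--Roblin measure.

Theorem~\ref{t:cover} is proved in Section~\ref{s:comparison}. We cut the
Poincar\'e series for $S(k)$ at length $(1+\eps)\log k$. For the shorter
geodesics, the two traces differ by terms indexed by
$\gamma\in\Gamma\setminus\{1\}$, whose sum is $\mc O(k^{C\eps})$. The longer
geodesics are handled together. Since $S$ and $\til S$ are both unitary,
they carry nearly the same flux on $M$ as on $\hh^2$, where the flux is a
classical volume. This gives a bound averaged in $k$, and the spectral gap
of Bourgain--Dyatlov~\cite{BD} removes the average.

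\subsection{Previous results}

Beenakker--van Houten~\cite{BvH} observed that deterministic scattering
produces no shot noise. Random matrix theory gives instead the Fano factor
$1/4$, see Jalabert--Pichard--Beenakker~\cite{JPB}, and the law
of~\cite{AAL} interpolates between the two regimes. It is supported by the
experiment of Oberholzer--Sukhorukov--Sch\"onenberger~\cite{OSS} and the
simulations of Tworzyd\l o--Tajic--Schomerus--Beenakker~\cite{TTSB}. The
separation of noiseless and noisy channels by the Ehrenfest time is due to
Silvestrov--Goorden--Beenakker~\cite{SGB}. Heuristic derivations by sums
over trajectories were given by Whitney--Jacquod~\cite{WJ} and others; see
Novaes~\cite{Nov} for a recent review. The closest rigorous result is
\cite[Theorem~2]{NZ}, which computes the noise of the Walsh model along a
geometric sequence of Planck constants.

For resonances of $M$, upper bounds with the exponent $\delta$ were proved
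by Zworski~\cite{Zw} and Guillop\'e--Lin--Zworski~\cite{GLZ}, following
Sj\"ostrand~\cite{Sj}; see the survey of Nonnenmacher~\cite{No}. Our
results concern singular values and give no lower bound on the number of
resonances.

The technique of estimating long trajectories in Hilbert--Schmidt norm by
the volume which has not escaped is taken from
Dyatlov--Guillarmou~\cite{DG1,DG2}. They use times up to $(1-\eps)\log k$
and obtain remainders $\mc O(k^{\delta+})$ in the local Weyl law and for
the scattering phase. Such an error would exceed the main term
in~\eqref{e:distribution}, which is why we need longer times.

Finally, our local model is a product of cutoffs in space and frequency.
Trace asymptotics for such operators go back to Landau--Widom~\cite{LW}
and Sobolev~\cite{So}, and bounds for sets with fractal boundary are given
by Hughes--Israel--Mayeli~\cite{HIM}. We do not use these results.

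\section{Asymptotics of transmission eigenvalues on the universal cover}
\label{s:cover}

\subsection{The scattering matrices}
\label{s:setup}

We use the disc model, except in \S\S\ref{s:rescale}--\ref{s:constant}. We
denote by $o$ its centre and by $|x-y|$ the Euclidean distance. If $x$ lies
in the component of $\Omega$ with endpoints $a,b$, put
\[
\rho(x)=\frac{|x-a|\,|x-b|}{|a-b|},\qquad dv=\frac{dx}{\rho(x)},\qquad
\sigma(x,y)=\log\frac{|x-y|^2}{\rho(x)\rho(y)} .
\]
M\"obius maps satisfy $|gx-gy|^2=|g'(x)||g'(y)||x-y|^2$. Hence
$\rho(\gamma x)=|\gamma'(x)|\rho(x)$ for $\gamma\in\Gamma$, and $dv$ and
$\sigma$ are $\Gamma$-invariant. One should think of $\sigma(x,y)$ as the
renormalized length of the geodesic from $y$ to $x$. We have
$\rho(x)\asymp d(x,\Lambda)$. Since $\Lambda$ is Ahlfors regular of
dimension $\delta$ (Sullivan~\cite{Su}, see also~\cite{BD}),
\begin{equation}
  \label{e:volume}
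\big|\{x:\ d(x,\Lambda)\leq h\}\big|\leq Ch^{1-\delta}.
\end{equation}

We also write $v$ for a primitive of $dv$ on each component; $\log\rho$ is
uniformly Lipschitz in $v$. Send the component of $x$ to $(0,\infty)$, so
that $v=\log x$. One finds that
$e^{\sigma(x,y)/2}=2\sinh(|v(x)-v(y)|/2)$ if $y$ is in the same component,
and $\sigma(x,y)\geq0$ otherwise. Also $\partial_{v(x)}\sigma=(x+y)/(x-y)$
in these coordinates.

Let $\ell_0$ be the length of the shortest closed geodesic of $M$. Fix
$\tau_0<-2$ such that $\sigma(x,y)\leq\tau_0+1$ implies
$|v(x)-v(y)|<\ell_0/10$. On the set $\{\sigma\geq\tau_0-1\}$, the
$v$-derivatives of $\sigma$ of each positive order in either variable are
bounded, and
\begin{equation}
  \label{e:separated}
|x-y|\geq c\max\big(\rho(x),\rho(y)\big).
\end{equation}
It follows that for all $x,y\in\Omega$,
\begin{equation}
  \label{e:rho-step}
\rho(x)\geq c\min\big(1,e^{-\sigma(x,y)}\big)\rho(y).
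\end{equation}

Let $\til\Sigma(s)$ be the operator on $(\Omega,dv)$ with kernel
$e^{-s\sigma(x,y)}$. For $\Re s>\delta$, let $\Sigma(s)$ be the operator on
$(Y,dv)$ with kernel $\sum_{\gamma\in\Gamma}e^{-s\sigma(x,\gamma y)}$. Here
and below, singularities on the diagonal are regularized by analytic
continuation in the exponent. The family $\Sigma(s)$ is meromorphic in
$s\in\mathbb C$. Up to a scalar of modulus one, which does not affect $T$,
the scattering matrices are
\[
S(k)=c_k\Sigma(\tfrac12+ik),\qquad
\til S(k)=c_k\til\Sigma(\tfrac12+ik),\qquad
c_k=\Big(\frac{k\tanh\pi k}{\pi}\Big)^{1/2},
\]
and they are unitary for real $k\neq0$. We refer to
Guillop\'e--Zworski~\cite{GZ} and Borthwick~\cite{Bo} for these facts.
Multiplication by powers of $\rho$ on both sides identifies $\til S(k)$
with the unitary operator $J$ on $L^2(\partial\hh^2,dx)$ with kernel
\[
J(x,y)=c_k|x-y|^{-1-2ik}.
\]
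This formula has the same form in both models of $\hh^2$.

Fix a real $\phi\in C_0^\infty(\Omega)$ with
$\sum_\gamma\phi(\gamma x)^2=1$. For bounded operators on $L^2(\Omega,dv)$
commuting with $\Gamma$, put $\tr_\Gamma A=\tr(\phi A\phi)$ and
$\|A\|_\Gamma=\|A\phi\|_{\HS}$. These do not depend on $\phi$, and they
have the usual properties of the trace and the Hilbert--Schmidt norm:
cyclicity, the Cauchy--Schwarz inequality, $\|A^*\|_\Gamma=\|A\|_\Gamma$
and $\|BA\|_\Gamma\leq\|B\|\,\|A\|_\Gamma$. See Atiyah~\cite{At}.

\subsection{Localization near the limit set}

\begin{lem}
  \label{l:nonstationary}
Let $a\in C^\infty(\partial\hh^2)$ and assume that at least one of $x,x'$
is at distance $\geq c$ from $\supp a$. Then for $k\geq1$ and all $N$,
\[
\Big|\int a(y)|x-y|^{-1-2ik}|x'-y|^{-1+2ik}\,dy\Big|
\leq C_N\big(1+k|x-x'|\big)^{-N},
\]
where $C_N$ depends only on $c$, $N$ and finitely many derivatives of $a$.
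\end{lem}

\begin{proof}
If both points are at distance $\geq c/2$ from $\supp a$, the derivative of
the phase $\log(|x-y|/|x'-y|)$ has modulus $|x-x'|/(|x-y||x'-y|)$. Its
higher derivatives are $\mc O(|x-x'|)$, and we integrate by parts.

Otherwise $|x-x'|\geq c/2$, and we may assume that $x$ is the distant point.
In the M\"obius coordinate $\zeta$ with $|\zeta|=|x'-y|/|x-y|$, the function
$a$ is compactly supported and the integral equals
\[
\frac1{|x-x'|}\int a\,|\zeta|^{-1+2ik}d\zeta
=\frac{(-2ik)^{-N}}{|x-x'|}\int
\big((\zeta\partial_\zeta)^Na\big)|\zeta|^{-1+2ik}d\zeta .
\]
The last integral converges absolutely for $N\geq1$.
\end{proof}

Until the end of \S\ref{s:rescale}, $F(\la)=\la(1-\la)p(\la)$ with
$p\geq0$ continuous, and we identify $\til T$ with
$\one_{\Omega_1}J^*\one_{\Omega_2}J\one_{\Omega_1}$. Let
$\phi_1=\phi\one_{\Omega_1}$, and let $V\subset\Omega_1$ be a compact
neighbourhood of $\supp\phi_1$. For $x\notin V$ put
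\[
u_x(y)=c_k\,\phi_1(y)|x-y|^{-1+2ik},\qquad
f_k(x)=\langle F(\til T)u_x,u_x\rangle\geq0 .
\]

\begin{lem}
  \label{l:localize}
We have $\tr_\Gamma F(\til T)=\int_{x\notin V}f_k\,dx+\mc O(k^{-\infty})$.
Moreover $\tr_\Gamma F(\til T)=\mc O(k^\delta)$, and for $R\geq1$
\begin{equation}
  \label{e:tails}
\int_{x\notin V,\ d(x,\Lambda)\geq R/k}f_k(x)\,dx\leq CR^{-1}k^\delta .
\end{equation}
\end{lem}

\begin{proof}
For $u\in L^2(\Omega_1)$, the inequality $F\leq C\min(\la,1-\la)$ gives
\begin{equation}
  \label{e:min}
\langle F(\til T)u,u\rangle\leq C\min_{i=1,2}\|\one_{\Omega_i}Ju\|^2 .
\end{equation}
Since $J$ is unitary,
$\tr_\Gamma F(\til T)=\|F(\til T)^{1/2}\phi_1J^*\|_{\HS}^2$. Insert
$\one_V+\one_{V^c}$ on the right. The second part contributes
$\int_{V^c}f_k\,dx$. By~\eqref{e:min}, the first contributes at most
$C\|\one_{\Omega_2}J\phi_1J^*\one_V\|_{\HS}^2$, which is
$\mc O(k^{-\infty})$ by Lemma~\ref{l:nonstationary}.

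The same lemma gives $|Ju_x(x')|\leq C_Nk(1+k|x-x'|)^{-N}$ for $x\notin V$
and all $x'$. One of the sets $\Omega_i$ is at distance at least
$d(x,\Lambda)$ from $x$, so~\eqref{e:min} implies
\[
f_k(x)\leq Ck\big(1+k\,d(x,\Lambda)\big)^{-2}.
\]
The remaining claims follow from~\eqref{e:volume} by summing over dyadic
values of $k\,d(x,\Lambda)$.
\end{proof}

\subsection{Rescaling and equidistribution}
\label{s:rescale}

We pass to the half-plane model with $\infty\in\Omega_2$. This does not
change the density $f_k(x)\,dx$. Let $U\subset\rr\setminus V$ be a compact
neighbourhood of $\Lambda$. For $x\in U$ and $h>0$, define
\[
X_x=\{\xi:\ x+1/\xi\in\Omega_1\},\qquad
\phi_x(\xi)=\phi_1(x+1/\xi),\qquad g_{x,h}(z)=x+hz .
\]
Then $\phi_x\in C_0^\infty(X_x)$ and $g_{x,h}\in G$. Let
$\mc Ff(z)=(2\pi)^{-1/2}\int e^{iz\xi}f(\xi)\,d\xi$. Our local model is
\[
T_{x,g}=\one_{X_x}\mc F^*\one_{g^{-1}\Omega_2}\mc F\one_{X_x},\qquad
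\Psi_F(x,g)=\langle F(T_{x,g})\phi_x,\phi_x\rangle,
\]
for $(x,g)\in U\times\Gamma\backslash G$. Since $\Lambda$ has Lebesgue
measure zero, the two cutoffs are strongly continuous in $x$ and $g$.
Therefore $\Psi_F$ is continuous.

\begin{lem}
  \label{l:model}
For $x\in U$ we have $f_k(x)=c_k^2\,\Psi_{F,k}(x,g_{x,1/2k})$, where
$\Psi_{F,k}\to\Psi_F$ uniformly on compact subsets of
$U\times\Gamma\backslash G$ as $k\to\infty$.
\end{lem}

\begin{proof}
Apply the unitary change of variables
$f\mapsto|\xi|^{-1+2ik}f(x+1/\xi)$ to the input of $J$, and
$f\mapsto(2k)^{-1/2}f(x+z/2k)$ to its output. Then $u_x$ becomes
$c_k\phi_x$, the input cutoff $\one_{\Omega_1}$ becomes $\one_{X_x}$, and
the output cutoff $\one_{\Omega_2}$ becomes $\one_{g^{-1}\Omega_2}$ with
$g=g_{x,1/2k}$. The operator $J$ becomes the unitary operator $\mc F_k$,
independent of $x$, with kernel
\[
(2k)^{-1/2}c_k\Big|1-\frac{z\xi}{2k}\Big|^{-1-2ik}.
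\]
Define $\Psi_{F,k}$ in the same way as $\Psi_F$, with $\mc F_k$ in place of
$\mc F$.

The kernel of $\mc F_k$ tends to $(2\pi)^{-1/2}e^{iz\xi}$ locally
uniformly. Thus $\mc F_k\to\mc F$ weakly. As all these operators are
unitary, $\mc F_k\to\mc F$ and $\mc F_k^*\to\mc F^*$ strongly. Continuous
functional calculus preserves strong convergence of self-adjoint
contractions. Hence $\Psi_{F,k}(x_k,g_k)\to\Psi_F(x,g)$ whenever
$(x_k,g_k)\to(x,g)$, which is the claim.
\end{proof}

Identify $g\in G$ with the image under $g$ of the downward unit vector at
$i$. The vectors $g_{x,h}$, $x\in\rr$, form a horocycle which expands as
$h\to0$. In the coordinates $g(z)=u-1/(a+bz)$, with $a,u\in\rr$ and $b>0$,
the Burger--Roblin measure is
\begin{equation}
  \label{e:BR}
d\BR=b^{\delta-2}\,d\mu(u)\,da\,db .
\end{equation}
It is $\Gamma$-invariant and descends to $\Gamma\backslash G$. We use the
equidistribution theorem of Roblin~\cite{Ro}, see Oh--Shah
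\cite[Theorem~1.8]{OS}: for $\Psi\in C_c(\rr\times\Gamma\backslash G)$,
\begin{equation}
  \label{e:roblin}
\lim_{h\to0}h^{\delta-1}\int\Psi(x,g_{x,h})\,dx
=\frac1{|m|}\iint\Psi(x,g)\,d\mu(x)\,d\BR(g).
\end{equation}
It is stated there for the product of an indicator function of $x$ and a
function of $g$; the form~\eqref{e:roblin} follows by uniform
approximation.

Let $\nu$ be the restriction to $(0,1)$ of the following average of the
spectral measures of $T_{x,g}$:
\begin{equation}
  \label{e:nu}
\int F\,d\nu=\frac{2^\delta}{2\pi|m|}\iint
\langle F(T_{x,g})\phi_x,\phi_x\rangle\,d\mu(x)\,d\BR(g).
\end{equation}

\begin{prop}
  \label{p:limit}
The integral~\eqref{e:nu} is finite, and
$k^{-\delta}\tr_\Gamma F(\til T)\to\int F\,d\nu$ as $k\to\infty$.
\end{prop}

\begin{proof}
If $d(x,\Lambda)\leq R/k$ and $k$ is large, the point $x+i/2k$ is within a
distance depending only on $R$ of the convex hull of $\Lambda$. Thus
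$g_{x,1/2k}$ stays in a compact subset of $\Gamma\backslash G$. Choose
continuous cutoffs $\vartheta_R(x,g)\in[0,1]$, compactly supported in
$\operatorname{int}U\times\Gamma\backslash G$, which increase to $1$ on
$\Lambda\times\Gamma\backslash G$ as $R\to\infty$. We can arrange that
$\vartheta_R(x,g_{x,1/2k})=1$ for the above $x$ and $k$.

By Lemmas~\ref{l:localize} and~\ref{l:model},
\[
\tr_\Gamma F(\til T)=c_k^2\int(\vartheta_R\Psi_{F,k})(x,g_{x,1/2k})\,dx
+\mc O(R^{-1}k^\delta)+\mc O(k^{-\infty}).
\]
By~\eqref{e:roblin} applied to $\vartheta_R$, replacing $\Psi_{F,k}$ with
$\Psi_F$ costs $o(k^\delta)$ for fixed $R$. Since $c_k^2\sim k/\pi$, a
second application of~\eqref{e:roblin} gives
\[
\limsup_{k\to\infty}\Big|k^{-\delta}\tr_\Gamma F(\til T)
-\frac{2^\delta}{2\pi|m|}\iint\vartheta_R\Psi_F\,d\mu\,d\BR\Big|\leq\frac CR .
\]
Let $R\to\infty$ and use monotone convergence. The limit is finite by
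Lemma~\ref{l:localize}.
\end{proof}

\subsection{Computation of the constant}
\label{s:constant}

\begin{prop}
  \label{p:constant}
We have $\int\la(1-\la)\,d\nu=C_M$.
\end{prop}

\begin{proof}
Write $Z_g=g^{-1}\Omega_2$. We first show that
\begin{equation}
  \label{e:variogram}
\int_{\Gamma\backslash G}|\one_{Z_g}(z)-\one_{Z_g}(z')|^2\,d\BR(g)
=\mc I\,|z-z'|^{1-\delta}.
\end{equation}
Take $z<z'$ and put $\xi=a+bz$, $\xi'=a+bz'$ in~\eqref{e:BR}. Then
\[
d\BR=|z-z'|^{1-\delta}\,|\xi-\xi'|^{\delta-2}\,d\xi\,d\xi'\,d\mu(u),
\qquad \xi<\xi'.
\]
Under the substitution $y=u\pm1/\xi$, $y'=u\pm1/\xi'$, with either sign,
\begin{equation}
  \label{e:substitution}
|\xi-\xi'|^{\delta-2}\,d\xi\,d\xi'
=\frac{dy\,dy'}{|y-y'|^{2-\delta}|y-u|^\delta|y'-u|^\delta}.
\end{equation}
With the minus sign, $y=gz$ and $y'=gz'$. Almost everywhere, the integrand
in~\eqref{e:variogram} is $1$ when one of these points is in $\Omega_1$ and
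the other in $\Omega_2$, and $0$ otherwise. Each such unordered pair occurs
once. This proves~\eqref{e:variogram}.

For $F=\la(1-\la)$ we have
$\Psi_F(x,g)=\|\one_{\rr\setminus X_x}\mc F^*\one_{Z_g}\mc F\phi_x\|^2$.
Fix $\xi\notin X_x$ and consider the Schwartz function
$H(z)=(2\pi)^{-1/2}e^{-iz\xi}\mc F\phi_x(z)$. It satisfies
\[
\int H(z)e^{-iz\eta}dz=\phi_x(\xi+\eta),\qquad
\mc F^*\one_{Z_g}\mc F\phi_x(\xi)=\int_{Z_g}H\,dz .
\]
In particular $\int H\,dz=0$, so that
\[
\Big|\int_{Z_g}H\,dz\Big|^2=-\frac12\iint
|\one_{Z_g}(z)-\one_{Z_g}(z')|^2H(z)\overline{H(z')}\,dz\,dz' .
\]
Integrate in $g$ using~\eqref{e:variogram}, and insert the identity
\[
|z-z'|^{1-\delta}=a_\delta\int_\rr|e^{-iz\eta}-e^{-iz'\eta}|^2
|\eta|^{\delta-2}d\eta,\qquad
a_\delta=\frac{\mathbf\Gamma(2-\delta)\cos(\pi\delta/2)}{2\pi}.
\]
All the integrals converge absolutely, and we obtain
\[
\int|\mc F^*\one_{Z_g}\mc F\phi_x(\xi)|^2\,d\BR(g)
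=a_\delta\,\mc I\int\phi_x(\xi')^2|\xi-\xi'|^{\delta-2}d\xi' .
\]
Now integrate over $\xi\notin X_x$ and against $d\mu(x)$.
By~\eqref{e:substitution} with the plus sign, and since the translates of
$\phi_1^2$ sum to $1$ on $\Omega_1$, the result is $a_\delta\mc I^2$.
Together with~\eqref{e:nu} this gives~\eqref{e:CM}.
\end{proof}

\section{Comparison between the surface and its universal cover}
\label{s:comparison}

We return to the disc model. If $\til B$ is a $\Gamma$-invariant operator
on $\Omega$ whose kernel vanishes for large $\sigma$, the \emph{induced}
operator $B$ on $Y$ has kernel $\sum_\gamma\til B(x,\gamma y)$.

\subsection{Continuation to a strip}

Fix $\chi\in C^\infty(\rr)$, equal to $1$ near $-\infty$ and supported in
$(-\infty,\tau_0-1]$. Let $\Sigma^0(s)$ be induced by the kernel
$\chi(\sigma)e^{-s\sigma}$, and put $\Sigma^1=\Sigma-\Sigma^0$. On each
circle of $Y$, $\Sigma^0(s)$ is a convolution with singularity
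$|v|^{-2s}$. So for smooth $f$, the function $(s-\frac12)\Sigma^0(s)f$ is
holomorphic and polynomially bounded for $\frac14\leq\Re s\leq\frac12$.

\begin{lem}
  \label{l:strip}
There exist $\beta>0$, $N$, and a nonzero polynomial $q$ with
$q(\frac12)=0$, such that the kernel of $q(s)\Sigma^1(s)$ is holomorphic in
the strip $\frac12-\beta\leq\Re s\leq\frac32$ and is bounded there by
$C(1+|s|)^N$.
\end{lem}

\begin{proof}
Let $\Delta\geq0$ be the Laplacian on $M$ and
$R(s)=(\Delta-s(1-s))^{-1}$. By Bourgain--Dyatlov
\cite[Theorems~1 and~2]{BD}, for some $\beta\in(0,\frac14)$ the
continuation of $R(s)$ has finitely many poles in the strip. Moreover, for
each $\varphi\in C_0^\infty(M)$ the norm of $\varphi R(s)\varphi$ on
$L^2(M)$ is polynomially bounded there for large $|s|$. We let $q$ vanish
at $\frac12$ and at these poles, with their orders. It remains to express
$\Sigma^1$ through the cutoff resolvent.

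With $P(z,y)=(1-|z|^2)/|z-y|^2$, consider for $\Re s>1$ the Eisenstein
series
\[
E_y(z)=\sum_{\gamma\in\Gamma}\big(\rho(y)P(\gamma z,y)\big)^s .
\]
Define the boundary value of a function at $x\in\Omega$ as its limit when
$z\to x$, after division by $((1-|z|^2)/\rho(x))^s$. For $x\notin\Gamma y$,
the boundary value of $E_y$ is $\Sigma(s;x,y)$. If $f\in C_0^\infty(M)$,
the asymptotics of the Green function of $\hh^2$ show that the boundary
value of $R(s)f$ is $a(s)\int_ME_xf$, where
$a(s)=4^{-s}\mathbf\Gamma(s)/(2\sqrt\pi\,\mathbf\Gamma(s+\frac12))$.

Let $E^0_y$ and $\Sigma_{\rm cyl}(s;x,y)$ be the corresponding sums over
the cyclic stabilizer of the component of $y$. We regard them as functions
on the funnel, respectively the circle, containing $y$, and extend them by
zero to the other funnels and circles. These sums converge for $\Re s>0$.
Take $\psi\in C^\infty(M)$ vanishing near the convex core and equal to $1$
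near infinity, and put $f_y=[\Delta,\psi]E^0_y$. For $\Re s>1$ we have
$E_y-\psi E_y^0\in L^2(M)$, hence
\[
E_y=\psi E^0_y-R(s)f_y .
\]
Taking the boundary value at $x$, and then using the same identity for
$E_x$, we get
\[
\Sigma(s;x,y)=\Sigma_{\rm cyl}(s;x,y)
+a(s)\int_M\big(R(s)f_x-\psi E_x^0\big)f_y .
\]
In the strip, the functions $f_y$ are holomorphic in $s$, are supported in
a fixed compact set, and are $\mc O(1+|s|)$. On that set $E^0_x$ is bounded.
The kernel of $\Sigma_{\rm cyl}-\Sigma^0$ and the function $a(s)$ are also
holomorphic and bounded. The lemma follows.
\end{proof}

\subsection{The contribution of nontrivial group elements}

Fix $\eps\in(0,1)$ and put
\[
L=(1+\eps)\log k,\qquad s_k=\tfrac12+ik .
\]
We call $\til B$ \emph{admissible} if its kernel is
\[
k^{1/2}e^{-s_k\sigma(x,y)}\,b\big(\sigma(x,y)\big),\qquad
\supp b\subset[\tau_0-1,L+1],
\]
possibly multiplied by $\one_{\Omega_i}(x)\one_{\Omega_j}(y)$, where $b$
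and each of its derivatives are bounded uniformly in $k$.

\begin{lem}
  \label{l:loops}
If $\til B_1,\dots,\til B_{2n}$ are admissible, then with $C_n=5n(3n+2)$,
\[
\tr\big(B_1B_2^*\cdots B_{2n-1}B_{2n}^*\big)
=\tr_\Gamma\big(\til B_1\til B_2^*\cdots\til B_{2n-1}\til B_{2n}^*\big)
+\mc O(k^{C_n\eps}).
\]
\end{lem}

\begin{proof}
Let $\til B,\til B'$ be admissible, and let $\theta$ be a function on
$\Omega$ which is bounded together with its $v$-derivatives. The kernel $K$
of $\til B\theta\til B'^*$ is an integral in $y$ with phase $k\Phi$, where
$\Phi=\sigma(x,y)-\sigma(x',y)$. We have $|\partial_v\Phi|=2\kappa$, with
\begin{equation}
  \label{e:kappa}
\kappa=\frac{\rho(y)|x-x'|}{|x-y|\,|x'-y|}
=e^{(\sigma(x,x')-\sigma(x,y)-\sigma(x',y))/2}.
\end{equation}
By the second expression, all $v$-derivatives of $\kappa$ are
$\mc O(\kappa)$ on the support of the integrand. We integrate by parts with
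the operator $(1+k^2(\partial_v\Phi)^2)^{-1}(1+ik(\partial_v\Phi)\partial_v)$,
which preserves $e^{-ik\Phi}$. This gives
\begin{equation}
  \label{e:K}
|K(x,x')|\leq C_Nk\int e^{-(\sigma(x,y)+\sigma(x',y))/2}
(1+k\kappa)^{-N}dv(y),
\end{equation}
where the integral is over that support. Since $\sigma$ is symmetric, the
same bound holds for $\til B^*\theta\til B'$.

The trace on $Y$ is the sum over $\gamma\in\Gamma$ of the integrals
\begin{equation}
  \label{e:loop}
\int\phi(x_1)^2\prod_{j=1}^n\til B_{2j-1}(x_j,y_j)
\overline{\til B_{2j}(x_{j+1},y_j)}\,dv(x_j)\,dv(y_j),\qquad
x_{n+1}:=\gamma x_1 .
\end{equation}
The term $\gamma=1$ is the $\Gamma$-trace. For $x_1\in\supp\phi$ we have
$\rho(\gamma x_1)\asymp|\gamma'(x_1)|\asymp e^{-d(o,\gamma o)}$, and the
number of $\gamma$ with $e^{d(o,\gamma o)}\leq A$ is $\mc O(A)$.
By~\eqref{e:rho-step}, the number of nonzero terms and the $v$-volume of
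the region of integration are thus bounded by a power of $k$.

We first integrate in the variables $y_j$. If
$\sigma(x_j,x_{j+1})\geq4\eps\log k$, then $k\kappa\geq ck^\eps$
by~\eqref{e:kappa}, and~\eqref{e:K} is $\mc O(k^{-\infty})$. If this happens
for no $j$, then~\eqref{e:rho-step} shows that for large $k$,
\[
\rho(x_j)\geq\varrho:=k^{-5n\eps},\qquad j=1,\dots,n+1 .
\]
Up to $\mc O(k^{-\infty})$, we may therefore keep only the $\gamma$ with
$e^{d(o,\gamma o)}\leq C/\varrho$. We may also insert factors $\theta(x_j)$,
$2\leq j\leq n$, where $\theta$ has bounded $v$-derivatives, equals $1$ on
$\{\rho\geq\varrho\}$, and is supported in $\{\rho\geq c\varrho\}$.

In the resulting integral we instead integrate first in the variables
$x_j$. For $x_1$ we use the cutoff $\phi^2$ and the identity
$\til B_{2n}(\gamma x_1,y_n)=\til B_{2n}(x_1,\gamma^{-1}y_n)$. Consider
\eqref{e:K} with integration variable $x$ and outer variables $y,y'$. On
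the support we have $\kappa\geq c\varrho|y-y'|$, and~\eqref{e:separated}
gives $e^{-\sigma(x,y)/2}\leq C(\rho(y)/\rho(x))^{1/2}$. Each of the $n$
kernels is thus bounded by
\[
Ck\varrho^{-2}\big(\rho(y)\rho(y')\big)^{1/2}\big(1+k\varrho|y-y'|\big)^{-2},
\]
evaluated at the pairs $(y_1,y_2),\dots,(y_{n-1},y_n)$ and
$(\gamma^{-1}y_n,y_1)$. The powers of $\rho$ turn $dv(y_j)$ into $dy_j$, up
to the factor $|(\gamma^{-1})'(y_n)|^{1/2}\leq C\varrho^{-1/2}$. After
integrating in $y_1,\dots,y_{n-1}$, we find that the term for $\gamma$ is at
most
\begin{equation}
  \label{e:oneloop}
Ck\varrho^{-3n+1/2}\int\big(1+k\varrho|\gamma^{-1}y-y|\big)^{-2}dy .
\end{equation}

An element $\gamma\neq1$ is hyperbolic, with translation length
$\ell\geq\ell_0$ and fixed points $\gamma_\pm$. Conjugating it to a
dilation, one checks that
\[
|\gamma^{-1}y-y|=2\sinh(\ell/2)\,|(\gamma^{-1})'(y)|^{1/2}\,
\frac{|y-\gamma_+||y-\gamma_-|}{|\gamma_+-\gamma_-|}
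\geq c\varrho^{1/2}\min_\pm|y-\gamma_\pm| .
\]
So~\eqref{e:oneloop} is $\mc O(\varrho^{-3n-1})$. There are
$\mc O(\varrho^{-1})$ such terms, and $\varrho^{-3n-2}=k^{C_n\eps}$.
\end{proof}

\subsection{Truncation beyond the Ehrenfest time}

\begin{prop}
  \label{p:truncate}
Let $\eps>0$ be small enough and put $\eta=(1-\delta)\eps/4$. For large $k$
there are decompositions
\[
S(k)=S_0+S_L+S_\infty,\qquad \til S(k)=\til S_0+\til S_L+\til S_\infty,
\]
with $S_0,S_L$ induced by $\til S_0,\til S_L$, such that:
\begin{enumerate}
\item $\til S_0$ has kernel $c_ke^{-s_k\sigma}b_0(\sigma)$, where $b_0$ is
bounded in $C^\infty$, equals $1$ for $\sigma\leq\tau_0-1$ and vanishes for
$\sigma\geq\tau_0+1$;
\item $\til S_L$ is admissible and
$\|S_L\|+\|\til S_L\|\leq C(\log k)^{1/2}$;
\item $\|S_\infty\|_{\HS}+\|\til S_\infty\|_\Gamma\leq Ck^{\delta/2-\eta}$.
\end{enumerate}
\end{prop}

\begin{proof}
Take $w_0\in C_0^\infty((-1,1))$ with integral $1$. With $q$ from
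Lemma~\ref{l:strip}, put
\[
w=\frac{q(s_k+\partial_u)w_0}{q(s_k)},\qquad
W(s)=\int w(u)e^{-(s-s_k)u}du
=\frac{q(s)}{q(s_k)}\int w_0(u)e^{-(s-s_k)u}du .
\]
For large $k$, $w$ is bounded in $C_0^\infty((-1,1))$ and
$\int w=W(s_k)=1$. For $\tau\in\rr$, let $\til A(\tau)$ have kernel
$e^{-s_k\sigma}w(\tau-\sigma)$, and let $A(\tau)$ be the induced operator.
Inserting $\chi(\sigma)$ and $1-\chi(\sigma)$, we write $A=A^0+A^1$. Note
that $A(\tau)=A^1(\tau)$ for $\tau\geq\tau_0$.

Fourier inversion, applied term by term, gives for $f\in C^\infty(Y)$
\begin{equation}
  \label{e:inversion}
A^j(\tau)f=\frac1{2\pi i}\int_{\Re s=\alpha}e^{(s-s_k)\tau}
W(s)\Sigma^j(s)f\,ds,
\end{equation}
with $\alpha=\frac14$ for $j=0$ and $\alpha=\frac32$ for $j=1$. The factor
$q$ in $W$ cancels all poles, so both contours can be moved to
$\alpha=\frac12$. For $j=1$ we can continue to $\alpha=\frac12-\beta$, and
Lemma~\ref{l:strip} yields
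\begin{equation}
  \label{e:decay}
\|A(\tau)\|_{\HS}\leq Ck^Ne^{-\beta\tau},\qquad \tau\geq\tau_0 .
\end{equation}
Inverting~\eqref{e:inversion} at $s=s_k$ gives
$\Sigma^1(s_k)=\int_\rr A^1(\tau)\,d\tau$. Thus $S(k)=S_0+S_L+S_\infty$,
where
\[
S_L=c_k\int_{\tau_0}^LA(\tau)\,d\tau,\qquad
S_\infty=c_k\int_L^\infty A(\tau)\,d\tau,
\]
and $S_0$ is as in (1) with $b_0(\sigma)=\int_{-\infty}^{\tau_0-\sigma}w$.
We define the operators on $\Omega$ by the same formulas. Their sum is
$\til S(k)$, as one sees on the kernels, and $\til S_L$ is admissible.

We now use unitarity. Adding the two formulas~\eqref{e:inversion} with
$\alpha=\frac12$ and applying Plancherel's theorem, we get
\begin{equation}
  \label{e:plancherel}
\int_\rr\|A(\tau)f\|^2d\tau=\omega\|f\|^2,\qquad
\omega=\frac1{2\pi}\int_\rr\frac{|W(\frac12+ik')|^2}{c_{k'}^2}\,dk'
=\mc O(k^{-1}).
\end{equation}
The integrand has no singularity at $k'=0$, because $q(\frac12)=0$. The same
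argument, carried out at each point $x\in\Omega$, shows that
\eqref{e:plancherel} holds with the same $\omega$ for $\til A(\tau)$ and
$f\in C_0^\infty(\Omega)$. The norm bounds in (2) follow by the
Cauchy--Schwarz inequality in $\tau$.

Suppose that $f\in C^\infty(Y)$ is supported in an arc of length
$\ell_0/2$, and let $\til f$ be one lift of it to $\Omega$. For
$\tau\leq\tau_0$, the support of $\til A(\tau)\til f$ injects into $Y$, so
$\|A(\tau)f\|=\|\til A(\tau)\til f\|$. Subtracting this range of $\tau$
from~\eqref{e:plancherel}, we see that the integrals over $\tau\geq\tau_0$
also agree. Take a partition of unity $\sum\varphi_i^2=1$ on $Y$ subordinate
to such arcs, and sum over $f=\varphi_ie_{ij}$, where $(e_{ij})_j$ is a
smooth orthonormal basis on the $i$-th arc. We obtain
\begin{equation}
  \label{e:flux}
\int_{\tau_0}^\infty\|A(\tau)\|_{\HS}^2\,d\tau
=\int_{\tau_0}^\infty\|\til A(\tau)\|_\Gamma^2\,d\tau .
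\end{equation}

The norms on $\Omega$ are controlled by the escape rate. Let
$y\in\supp\phi$ and $\sigma(x,y)\geq\tau-1\geq\tau_0-1$. Then
$\rho(x)\leq Ce^{-\tau}$, and $e^{-\sigma}dv(x)\leq C\,dx$
by~\eqref{e:separated}. Hence~\eqref{e:volume} gives
\[
\|\til A(\tau)\|_\Gamma^2\leq Ce^{-(1-\delta)\tau},\qquad
\|\til S_\infty\|_\Gamma^2\leq Cke^{-(1-\delta)L}=Ck^{\delta-4\eta}.
\]
For $\tau_0\leq\tau\leq L$, the operators $k^{1/2}\til A(\tau)$ are
uniformly admissible. By Lemma~\ref{l:loops} with $n=1$, the two integrands
in~\eqref{e:flux} then differ by $\mc O(k^{C_1\eps-1})$. For $\eps$ small
enough we conclude that
\begin{equation}
  \label{e:tail}
k\int_L^\infty\|A(\tau)\|_{\HS}^2\,d\tau
\leq Ck^{\delta-4\eta}+Ck^{C_1\eps}\log k\leq Ck^{\delta-4\eta}.
\end{equation}
Finally, by~\eqref{e:decay} the range $\tau\geq C'\log k$ contributes
$\mc O(1)$ to $\|S_\infty\|_{\HS}$ if $C'$ is large. On the remaining range
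we apply Cauchy--Schwarz and~\eqref{e:tail}. This proves (3).
\end{proof}

\subsection{Proofs of the theorems}

We use the subscripts $0,L,\infty$ also for the blocks $\bt,\br$ of the
operators in Proposition~\ref{p:truncate}. The kernel of $\til S_0$ only
connects points in the same component of $\Omega$, so
$\bt=\bt_L+\bt_\infty$ and $\til\bt=\til\bt_L+\til\bt_\infty$.

\begin{proof}[Proof of Theorem~\ref{t:cover}]
It suffices to take $F(\la)=\la^{j+1}(1-\la)$ with $j\geq0$. Choose $\eps$
small enough for Proposition~\ref{p:truncate} and so that
$C_{j+2}\eps<\delta/2$. Put $D=\bt\br^*$ and $Q=(\bt\bt^*)^j$. By unitarity,
$\br^*\br=1-T$ on $L^2(Y_1)$, and therefore
\[
\tr F(T)=\tr(QDD^*).
\]
Define $D_L=\bt_L\br_L^*$ and $Q_L=(\bt_L\bt_L^*)^j$, and similarly on
$\Omega$. We have
\[
D-D_L=\bt_\infty\br^*+\bt_L\br_\infty^*+\bt_L\br_0^* .
\]

We claim that the last term is negligible. Consider the kernel of
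$\til\bt_L\til\br_0^*$ at $x\in\Omega_2$ and $x'\in\supp\phi_1$. Up to a
factor $\mc O(k)$, it is the integral in Lemma~\ref{l:nonstationary} with
$a(y)=b(\sigma(x,y))\overline{b_0(\sigma(x',y))}$, where $b$ is the cutoff
of $\til S_L$. This function is bounded in $C^\infty$ and is supported in a
fixed compact subset of $\Omega_1$, and $|x-x'|\geq c$. So the kernel is
$\mc O(k^{-\infty})$. It vanishes unless $\rho(x)\geq k^{-C}$. Hence both
$\|\til\bt_L\til\br_0^*\|_\Gamma$ and $\|\bt_L\br_0^*\|_{\HS}$ are
$\mc O(k^{-\infty})$.

Proposition~\ref{p:truncate} now gives
\begin{equation}
  \label{e:differences}
\|D-D_L\|_{\HS}+\|Q-Q_L\|_{\HS}\leq Ck^{\delta/2-\eta}(\log k)^C,\qquad
\|D_L\|\leq C\log k,
\end{equation}
and the same bounds on $\Omega$ with $\|\cdot\|_\Gamma$ in place of
$\|\cdot\|_{\HS}$. By Lemma~\ref{l:localize},
$\|\til D\|_\Gamma^2=\tr_\Gamma\til T(1-\til T)=\mc O(k^\delta)$. Thus
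$\|\til D_L\|_\Gamma=\mc O(k^{\delta/2})$. Lemma~\ref{l:loops} with $n=2$
gives $\|D_L\|_{\HS}=\mc O(k^{\delta/2})$, and~\eqref{e:differences} gives
the same bound for $D$. Since $\|Q\|\leq1$,
\[
\begin{split}
|\tr(QDD^*)-\tr(Q_LD_LD_L^*)|\leq{}&
\|D-D_L\|_{\HS}\big(\|D\|_{\HS}+\|D_L\|_{\HS}\big)\\
&+\|Q-Q_L\|_{\HS}\,\|D_L\|\,\|D_L\|_{\HS}.
\end{split}
\]
The right hand side is $\mc O(k^{\delta-\eta/2})$, and the same estimate
holds for the $\Gamma$-traces. Finally, Lemma~\ref{l:loops} with $n=j+2$
shows that
\[
\tr(Q_LD_LD_L^*)=\tr_\Gamma(\til Q_L\til D_L\til D_L^*)+\mc O(k^{\delta/2}),
\]
which completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:distribution}]
By Theorem~\ref{t:cover} and Proposition~\ref{p:limit}, the limit
\eqref{e:distribution} holds for $p(\la)=\la^j$, $j\geq0$. In other words,
every moment of the positive measure
$k^{-\delta}\sum_jT_j(1-T_j)\delta_{T_j}$ on $[0,1]$ converges to the
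corresponding moment of $\la(1-\la)\nu$. The Weierstrass theorem
extends~\eqref{e:distribution} to continuous $p$. The total mass is given by
Proposition~\ref{p:constant}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:noise}]
The formula for $\mc N(k)$ is Theorem~\ref{t:distribution} with $p=1$. For
the conductance, the kernel of $J$ gives directly
\[
\|\til\bt\|_\Gamma^2=c_k^2\int_{\Omega_1}\int_{\Omega_2}
\frac{\phi(y)^2}{|x-y|^2}\,dx\,dy=c_k^2\,\mc V .
\]
By Proposition~\ref{p:truncate}, replacing $\bt,\til\bt$ by
$\bt_L,\til\bt_L$ changes their Hilbert--Schmidt and $\Gamma$-norms by
$\mc O(k^{\delta/2})$. By Lemma~\ref{l:loops},
$\|\bt_L\|_{\HS}^2=\|\til\bt_L\|_\Gamma^2+\mc O(k^\delta)$ for small $\eps$.
Hence $\mc G(k)^{1/2}=\|\bt\|_{\HS}=c_k\mc V^{1/2}+\mc O(k^{\delta/2})$, and
squaring gives~\eqref{e:main}.
\end{proof}

\end{document}
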